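\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\RR}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\bG}{\mathbf G}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\av}[1]{\frac{1}{|#1|}\int_{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[H\"older continuity of $p$-harmonic maps]
{H\"older continuity of $p$-harmonic maps on Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study vector-valued weak solutions of the subelliptic $p$-Laplace
system on the Heisenberg group $\Hn$. We prove that they are
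everywhere H\"older continuous for every $n\geq 1$ and every
$p\geq 2$. The same is true on strictly pseudoconvex CR manifolds,
and on all but finitely many groups of Heisenberg type. On $\Hn$ with
$n\geq 40$ the result holds for all $1<p<\infty$. The estimates
improve with the dimension: the horizontal gradient is locally
integrable to a power of order $n^2$, and the H\"older exponent is
$1-O(1/n)$, independently of $p$ and of the number of components.
\end{abstract}

\maketitle

\section{Introduction}

A fundamental theorem of K. Uhlenbeck \cite{U} asserts that, when
$p\geq 2$, every $\RR^N$-valued weak solution of the Euclidean system
\begin{equation}\label{eucl}
\operatorname{div}(|Du|^{p-2}Du)\ =\ 0
\end{equation}
has a locally H\"older continuous gradient. For $1<p<2$ see
\cite{To}, \cite{AF} and \cite{Ha}. This is an exceptional property.
For $N>1$ there is no general De Giorgi--Nash theory, and minimizers
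of smooth uniformly convex functionals can even be unbounded
\cite{SY}. What singles out \eqref{eucl} is that a power of $|Du|$ is
a subsolution of a scalar uniformly elliptic equation.

In a Carnot-Carath\'eodory space generated by vector fields
$X=\{X_i\}$ the counterpart of \eqref{eucl} is
\begin{equation}\label{sys}
\sum_i X_i^*(|Xu|^{p-2}X_iu)\ =\ 0,\qquad u:\Om\to\RR^N .
\end{equation}
We call its weak solutions \emph{$p$-harmonic maps}. For $N=1$,
equation \eqref{sys} is the basis of a rich potential theory, which
Danielli, Garofalo and Phuc \cite{DGP} used to derive Hardy-Sobolev
inequalities. That theory starts from the interior estimate
\begin{equation}\label{holder}
|u(x)-u(y)|\ \leq\ C\left(\frac{d(x,y)}{R}\right)^{\alpha}
\left(\av{B_{4R}}|u|^p\right)^{\frac1p},\qquad x,y\in B_{R/8},
\end{equation}
which follows from the Harnack inequality of \cite{CDG}. The sharp
inequalities in \cite{DGP} assume, in addition, a bound on a
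horizontal gradient. In the Heisenberg group $\Hn$ the gradient
regularity of scalar solutions was settled for all $p$ by Zhong
\cite{Z} and Mukherjee and Zhong \cite{MZ}, following \cite{C},
\cite{D}, \cite{DM}, \cite{MM} and \cite{MZZ}. See \cite{CM} for
vector fields of step two, and \cite{CCZ} for a survey.

Much less is known for $N>1$. The proof of \eqref{holder} in
\cite{CDG} is scalar, and the subsolution property behind Uhlenbeck's
theorem is lost because the $X_i$ do not commute. Regularity outside
a set of measure zero has been proved for various classes of
subelliptic systems, see \cite{CG}, \cite{Fo} and \cite{Sh}. To our
knowledge, continuity at every point was available only for $p$ close
to $2$, see \cite{YZ}, and for $p$ above, or slightly below, the
homogeneous dimension $Q=2n+2$, where it follows from Morrey's
embedding and Gehring's lemma. The introduction of \cite{Z} remarks
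that its ideas can be applied to vectorial functionals, but gives no
statement or proof. As we explain in Remark \ref{R:zhong}, the
quadratic form on which its key vertical estimates rest is indefinite
when $N>1$ and $p\neq 2$.

In this paper we prove \eqref{holder} for $p$-harmonic maps on
\emph{every Heisenberg group, for every $p\geq 2$ and every $N$}, see
Theorem \ref{T:main}. For $n\geq 3$ one can take any
\begin{equation}\label{alphan}
\alpha\ <\ \alpha_n\ :=\ 1-\frac{4}{n+\sqrt{n^2-4}}\ .
\end{equation}
We stress that $\alpha_n$ does not depend on $p$, and tends to $1$ as
$n\to\infty$. The result is a consequence of the reverse H\"older
inequality
\begin{equation}\label{rh}
\left(\av{B_R}|Xu|^r\right)^{\frac1r}\ \leq\
C\left(\av{B_{2R}}|Xu|^p\right)^{\frac1p},
\end{equation}
which we establish for all $r<\frac12(n+1)(n+\sqrt{n^2-4})$. This
exponent is quadratic in $n$, whereas the Morrey threshold $Q$ is
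linear in $n$. The same proof gives \eqref{holder} on all but
finitely many groups of Heisenberg type (Theorem \ref{T:htype}).

Our approach is based on Uhlenbeck's weighted Bochner identity with
weight $|Xu|^{q-2}$. In $\Hn$ it contains one additional term,
\begin{equation}\label{bad}
2\int |Xu|^{q-2}\,\la J\,Xu,\,T\,Xu\ra ,
\end{equation}
where $T$ is the vertical vector field and $J$ is the complex
structure. In the scalar theory this term is controlled through the
equation satisfied by $Tu$. We use instead that $T$ is an average of
$n$ commutators, and integrate by parts. This expresses \eqref{bad}
through second horizontal derivatives, with a factor $2/n$.
Differentiating the weight costs a factor $q$, but only in a mixed
product. One of its two factors is $X|Xu|$, whose square has
coefficient $q-1$ in the Bochner identity. Hence \eqref{bad} can be
absorbed as long as $q^2<n^2(q-1)$.

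Without weights, this integration by parts is the classical
inequality $n|T|\leq-\sum X_i^2$ of \cite{FS}. It underlies the
Cordes-type estimates for second derivatives of scalar solutions in
\cite{DM}; see also \cite{ChM} and \cite{LPZ} for related estimates,
and \cite{Gr} for the CR Bochner formula. The new point here is that
it tolerates weights of very high order, for systems as well as for
equations.

We now discuss the range $1<p<2$. The argument just described still
works if $n\geq3$ and
\begin{equation}\label{pn}
p\ >\ p_n\ :=\ n+1-\sqrt{n^2-4}\ ,
\end{equation}
a number of size $1+2/n$. As $p\to1$ the Bochner identity degenerates
in one direction, which depends on the solution. To handle this we
write $T$ as a combination of commutators with solution-dependent
coefficients, chosen so as to avoid that direction. For $n\geq 40$
this yields \eqref{holder} for \emph{all} $1<p<\infty$, with
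$\alpha=1-24/n$. Theorem \ref{T:summa} collects the results on $\Hn$,
and in section \ref{S:cr} we transfer them to CR manifolds.

In closing we mention what is not proved here. We do not obtain
boundedness of $Xu$. For $p<2$ we leave open the case $n=2$, and the
case $3\leq n\leq 39$ with $p\leq p_n$.

\section{Preliminaries}\label{S:pre}

Let $J^1,\dots,J^k$ be real skew-symmetric $2n\times 2n$ matrices
such that
\begin{equation}\label{cliff}
J^\ell J^{\ell'}+J^{\ell'}J^\ell\ =\ -2\delta_{\ell\ell'}I .
\end{equation}
The associated group of Heisenberg type \cite{K} is
$\bG=\RR^{2n}\times\RR^k$, with the product
\[
(z,t)(z',t')\ =\ \Big(z+z',\ \big(t_\ell+t'_\ell+\tfrac12\la z,J^\ell
z'\ra\big)_{\ell=1}^k\Big).
\]
For $k=1$ this is $\Hn$, and we write $J=J^1$. The left-invariant
vector fields
\[
X_j=\partial_{z_j}+\tfrac12\sum_{i,\ell}z_iJ^\ell_{ij}\partial_{t_\ell},
\qquad T_\ell=\partial_{t_\ell}
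\]
are divergence free, the $T_\ell$ commute with all of them, and
$[X_i,X_j]=\sum_\ell J^\ell_{ij}T_\ell$. We denote by $d$ the
Carnot-Carath\'eodory distance, and by $B_R=B(x_0,R)$ its balls. All
integrals are with respect to Lebesgue measure, and $|B_R|=cR^Q$ with
$Q=2n+2k$. We set
\[
\chi\ =\ \frac{Q}{Q-2}\ .
\]

The space $S^{1,p}(\Om)$ consists of the $L^p$ maps with $Xu\in L^p$,
and $S^{1,p}_0(\Om)$ is the closure of $C_0^\infty(\Om)$. Matrices
carry the Hilbert-Schmidt norm $|\cdot|$, and $\|\cdot\|_{op}$ is the
operator norm. We will use the Folland-Stein embedding \cite{F}
\begin{equation}\label{sob}
\|f\|_{L^{2\chi}(\bG)}\ \leq\ C\,\|Xf\|_{L^2(\bG)},\qquad
f\in C_0^\infty(\bG),
\end{equation}
and the Poincar\'e inequalities in $S^{1,p}_0(B_R)$ and in
$S^{1,p}(B_R)$, see \cite{J}. By the usual telescoping argument the
latter implies Morrey's lemma.

\begin{lemma}\label{L:morrey}
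Let $0<\alpha<1$ and $f\in S^{1,p}(B_R)$. Suppose that
\[
\rho\left(\av{B(x,\rho)}|Xf|^p\right)^{\frac1p}\leq M\rho^\alpha
\qquad\text{for all }x\in B_{R/8},\ 0<\rho\leq R/2 .
\]
Then $f$ has a representative with $|f(x)-f(y)|\leq CMd(x,y)^\alpha$
in $B_{R/8}$.
\end{lemma}

Let $1<p<\infty$. A map $u\in S^{1,p}_{\rm loc}(\Om;\RR^N)$ is
$p$-harmonic if
\[
\int_\Om|Xu|^{p-2}\la Xu,X\varphi\ra\ =\ 0\qquad\text{for all }
\varphi\in C_0^\infty(\Om;\RR^N).
\]
By strict convexity, $u$ is then the only minimizer of
$\int_B|Xv|^p$ in $u+S_0^{1,p}(B)$, for every ball $B\Subset\Om$.

\begin{definition}\label{D:adm}
An exponent $r>p$ is \emph{admissible} for $(\bG,p)$ if for every $N$
there is $C=C(\bG,N,p,r)$ such that \eqref{rh} holds for all
$p$-harmonic maps $u:\Om\to\RR^N$ and all balls $B_{2R}\Subset\Om$.
\end{definition}

\begin{lemma}\label{L:adm}
If $r>Q$ is admissible, then every $p$-harmonic map satisfies
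\eqref{holder} with $\alpha=1-Q/r$, whenever $B_{4R}\Subset\Om$.
\end{lemma}

\begin{proof}
Testing the system with $\eta^pu$, where $\eta$ is a cut-off
function, gives
$\int_{B_{2R}}|Xu|^p\leq CR^{-p}\int_{B_{4R}}|u|^p$. If
$B(x,\rho)\subset B_R$, then H\"older's inequality and \eqref{rh}
yield
\[
\rho\left(\av{B(x,\rho)}|Xu|^p\right)^{\frac1p}\leq
C\left(\frac\rho R\right)^{1-\frac Qr}
\left(\av{B_{4R}}|u|^p\right)^{\frac1p}.
\]
We conclude by Lemma \ref{L:morrey}.
\end{proof}

All our computations will be performed on the Riemannian
approximation of \eqref{sys}, as in \cite{CCZ}. Let $0<\ve\leq1$ and
$m=2n+k$, and put
\[
Z_i=X_i\quad(1\leq i\leq 2n),\qquad Z_{2n+\ell}=\ve T_\ell\quad
(1\leq\ell\leq k).
\]
We extend $J^\ell$ by zeros to an $m\times m$ matrix. Henceforth,
repeated indices $i,j,l$ are summed from $1$ to $m$. By
\eqref{cliff}, $J^\ell_{ij}J^{\ell'}_{ij}=2n\delta_{\ell\ell'}$, and
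therefore
\begin{equation}\label{comm}
[Z_i,Z_j]=\sum_\ell J^\ell_{ij}T_\ell,\qquad
J^\ell_{ij}Z_iZ_j=nT_\ell .
\end{equation}
For a map $v$ with values in $\RR^N$ we write
\[
\xi_j=Z_jv,\qquad H=(\ve^2+|\xi|^2)^{\frac12},\qquad w=H^{p-2},\qquad
|D|^2=\sum_{i,j}|Z_i\xi_j|^2 .
\]
The Euler-Lagrange system of $\int H^p$ on the ball $B_2$ centered at
the identity is
\begin{equation}\label{reg}
Z_i(w\,\xi_i)\ =\ 0\qquad\text{in }B_2 .
\end{equation}
The $Z_i$ are an orthonormal frame for a smooth Riemannian metric,
whose volume is a constant multiple of Lebesgue measure. We can thus
apply the following classical result, see \cite{U}, \cite{To} and
\cite{Ha}.

\begin{theorem}\label{T:smooth}
Let $g$ be a smooth Riemannian metric on an open subset of $\RR^m$,
and let $\ve>0$, $1<p<\infty$. Every $\RR^N$-valued local minimizer
$v\in W^{1,p}_{\rm loc}$ of $\int(\ve^2+|dv|_g^2)^{p/2}\,d{\rm vol}_g$
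has a locally H\"older continuous gradient. Consequently, by Schauder
theory, it is smooth.
\end{theorem}

From now on $v$ is a smooth solution of \eqref{reg}, and
\emph{constants never depend on $\ve$ or on $v$}. We write
\[
s\rightsquigarrow r
\]
if for all $0<\sigma<\tau\leq2$ there is a constant $C$ such that
$\|H\|_{L^r(B_\sigma)}\leq C\|H\|_{L^s(B_\tau)}$ for all such $\ve$
and $v$. This relation is transitive, and it holds trivially when
$r\leq s$.

\begin{lemma}\label{L:approx}
If $r>p$ and $p\rightsquigarrow r$, then $r$ is admissible.
\end{lemma}

\begin{proof}
After a left translation and a dilation we may assume that $R=1$ and
that the balls are centered at the identity. By group convolution we
find maps $u_j$, smooth near $\overline{B}_2$, with $u_j\to u$ in
$S^{1,p}(B_2)$. Choose $\ve_j\to0$ such that
$\ve_j\|T_\ell u_j\|_{L^p(B_2)}\to0$ for each $\ell$. Let $v_j$
minimize $\int_{B_2}H^p$, with $\ve=\ve_j$, in the class
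$u_j+W_0^{1,p}(B_2)$, and let $H_j$ be the corresponding function
$H$. By Theorem \ref{T:smooth}, $v_j$ is a smooth solution of
\eqref{reg}. Comparison with $u_j$ gives
\begin{equation}\label{limsup}
\limsup_{j\to\infty}\int_{B_2}H_j^p\ \leq\ \int_{B_2}|Xu|^p .
\end{equation}
Since $v_j-u_j\in S_0^{1,p}(B_2)$, a subsequence of $v_j$ converges
weakly in $S^{1,p}(B_2)$ to an element of $u+S^{1,p}_0(B_2)$. By
\eqref{limsup} its energy does not exceed that of $u$, so it equals
$u$. Weak lower semicontinuity now gives
\[
\|Xu\|_{L^r(B_1)}\leq\liminf_{j\to\infty}\|H_j\|_{L^r(B_1)}\leq
C\|Xu\|_{L^p(B_2)} .\qedhere
\]
\end{proof}

The relation $p\rightsquigarrow r$ will be obtained from the weighted
Caccioppoli inequality
\begin{equation}\label{cacc}
\int\eta^2H^{q-2}|D|^2\ \leq\ C\int|Z\eta|^2H^q,\qquad
\eta\in C_0^\infty(B_2).
\end{equation}

\begin{lemma}\label{L:iter}
If \eqref{cacc} holds for every $q\in[q_0,q_1]$, where $q_0>1$, then
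$q_0\rightsquigarrow\chi q_1$.
\end{lemma}

\begin{proof}
Since $|XH|\leq|D|$, inequality \eqref{sob} gives
\begin{equation}\label{sobH}
\|\eta H^{q/2}\|_{L^{2\chi}}^2\ \leq\ C\int\eta^2H^{q-2}|D|^2
+C\int|X\eta|^2H^q .
\end{equation}
Moreover $|Z\eta|\leq|X\eta|+|T\eta|$, because $\ve\leq1$. Hence
$q\rightsquigarrow\chi q$ for every $q\in[q_0,q_1]$, and finitely
many such steps lead from $q_0$ to $\chi q_1$.
\end{proof}

\section{Weighted Caccioppoli inequalities}\label{S:cacc}

We begin with the Bochner identity for \eqref{reg}. Let
\[
h_i=Z_iH,\qquad P_{ij}=\frac{\xi_i\cdot\xi_j}{H^2},\qquad
\Theta_\ell=J^\ell_{ij}\,\xi_j\cdot T_\ell\xi_i,\qquad
\Theta=\sum_\ell\Theta_\ell .
\]
The matrix $P$ is symmetric and nonnegative, with
$\operatorname{tr}P\leq1$. Also $|h|\leq|D|$. For $q\geq p$ we define
\begin{equation}\label{Q}
\cQ_q\ =\ |D|^2+(p-2)|h|^2+(q-p)\big(|h|^2+(p-2)\la Ph,h\ra\big).
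\end{equation}
Since $0\leq P\leq I$, we have
\begin{equation}\label{Qlow}
\cQ_q\ \geq\ \big(|D|^2-|h|^2\big)+\mu(q)|h|^2,\qquad
\mu(q)=\begin{cases}q-1,&p\geq2,\\ (p-1)(q-p+1),&p<2.\end{cases}
\end{equation}
In particular, $\cQ_q\geq\min\{1,p-1\}|D|^2$.

\begin{lemma}\label{L:bochner}
For $q\geq p$ and $\eta\in C_0^\infty(B_2)$ one has
\begin{equation}\label{bochner}
\int\eta^2H^{q-2}(\cQ_q+2\Theta)\ =\
-2\int\eta H^{q-1}\la h+(p-2)Ph,Z\eta\ra .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\ell$ is summed as well. By \eqref{comm},
$Z_j\xi_i=Z_i\xi_j+J^\ell_{ji}T_\ell v$. Applying $Z_j$ to
\eqref{reg} and commuting, we find
\begin{equation}\label{diff}
Z_i\big[(Z_jw)\xi_i+wZ_i\xi_j\big]+J^\ell_{ji}Z_i(wT_\ell v)
+J^\ell_{ji}T_\ell(w\xi_i)\ =\ 0 .
\end{equation}
We take the scalar product with $\xi_j$ and sum over $j$. Note that
\[
\xi_j\cdot Z_i\xi_j=Hh_i,\qquad
\xi_i\cdot Z_i\xi_j=Hh_j+J^\ell_{ij}\xi_i\cdot T_\ell v .
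\]
The first term of \eqref{diff} therefore contributes
\[
Z_i\big[(Z_jw)\xi_i\cdot\xi_j+wHh_i\big]-w|D|^2
-(Z_jw)\big(Hh_j+J^\ell_{ij}\xi_i\cdot T_\ell v\big).
\]
The second contributes
$(Z_jw)J^\ell_{ij}\xi_i\cdot T_\ell v-w\Theta$. The third contributes
$-w\Theta$, because $J^\ell_{ji}\xi_j\cdot\xi_i=0$. The terms
containing $T_\ell v$ cancel. Since $Z_jw=(p-2)H^{p-3}h_j$, we obtain
\[
Z_i\Big[H^{p-1}\big(h_i+(p-2)P_{ij}h_j\big)\Big]\ =\
H^{p-2}\big(|D|^2+(p-2)|h|^2+2\Theta\big).
\]
Multiplying by $\eta^2H^{q-p}$ and integrating by parts gives
\eqref{bochner}.
\end{proof}

A first bound for $\Theta$ comes from the system satisfied by
$T_\ell v$. This is the method of \cite{C}, \cite{MM} and \cite{Z},
used here only at the $L^2$ level. We interpret $pQ/(Q-4)$ as
$\infty$ when $Q=4$.

\begin{lemma}\label{L:vert}
For every $1<p<\infty$ and every $r<pQ/(Q-4)$ one has
$p\rightsquigarrow r$.
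\end{lemma}

\begin{proof}
Fix $\sigma<\tau$ and $\eta\in C_0^\infty(B_\tau)$ with
$0\leq\eta\leq1$ and $\eta=1$ on $B_\sigma$. Constants may depend on
$\eta$. Applying $T_\ell$ to \eqref{reg} we get
\[
Z_i\Big[w\big(T_\ell\xi_i+(p-2)H^{-1}(T_\ell H)\xi_i\big)\Big]=0 .
\]
We test this with $\eta^4T_\ell v$. The principal term is
$\eta^4w(|T_\ell\xi|^2+(p-2)(T_\ell H)^2)$, where
$|T_\ell H|\leq|T_\ell\xi|$. Also, $|T_\ell v|\leq C|D|$ by
\eqref{comm}. Young's inequality thus gives
\begin{equation}\label{vert}
\mathcal V:=\sum_\ell\int\eta^4w|T_\ell\xi|^2\ \leq\
C\int\eta^2w|D|^2 .
\end{equation}
On the other hand $|\Theta|\leq H\sum_\ell|T_\ell\xi|$. From
\eqref{bochner}, \eqref{Qlow} and the Cauchy-Schwarz inequality we
infer, for $q\geq p$,
\begin{equation}\label{vert2}
\int\eta^2H^{q-2}|D|^2\ \leq\ C\int_{B_\tau}H^q+C\,\mathcal
V^{\frac12}\left(\int_{B_\tau}H^{2q-p}\right)^{\frac12}.
\end{equation}
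Inequalities \eqref{vert} and \eqref{vert2} with $q=p$ imply
$\mathcal V\leq C\int_{B_\tau}H^p$. For general $q$, let
$s=2q-p\geq q$. The right-hand side of \eqref{vert2} is then at most
$C\|H\|^q_{L^s(B_\tau)}$. By \eqref{sobH} we conclude that
\[
s\rightsquigarrow\tfrac\chi2(s+p)\qquad\text{for every }s\geq p .
\]
The sequence $s_0=p$, $s_{j+1}=\frac\chi2(s_j+p)$ increases to
$pQ/(Q-4)$, and the lemma follows.
\end{proof}

\begin{remark}\label{R:zhong}
For $N=1$, the proof in \cite{Z} continues by testing the vertical
equation with $\eta^2|Tu|^\beta Tu$ for arbitrarily large $\beta$.
For a system on $\Hn$ this produces the weight
$|Xu|^{p-2}|Tu|^\beta$ times the form
\[
|W|^2+(p-2)\la\nu,W\ra^2+\beta\Big(|e^tW|^2+(p-2)\la\nu,W\ra\la
e^t\nu,e^tW\ra\Big),
\]
where $W=XTu$, $\nu=Xu/|Xu|$ and $e=Tu/|Tu|$. If $N=1$ this form is
positive. If $N\geq2$, take unit vectors $e'\perp e$ in $\RR^N$ and
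$f\in\RR^{2n}$, and let $\nu=2^{-1/2}(e+e')\otimes f$,
$W=(e+\lambda e')\otimes f$. The coefficient of $\beta$ is then
$1+(p-2)(1+\lambda)/2$, which is negative for a suitable $\lambda$
whenever $p\neq2$. So the form is indefinite for large $\beta$.
\end{remark}

Lemma \ref{L:vert} reaches exponents $r>Q$ only when $p>Q-4$. We now
treat $\Theta$ without differentiating the system in the vertical
directions.

It is convenient to view $H$ as the length of a vector on which the
complex structures act isometrically. Fix a unit vector
$e\in\RR^{2n}$. Let $\Xi$ be the matrix with $2n$ columns whose rows
are
\[
(\xi_1^a,\dots,\xi_{2n}^a),\qquad \xi^a_{2n+\ell}\,e,\qquad \ve\,e
\qquad(1\leq a\leq N,\ 1\leq\ell\leq k).
\]
Let $\cJ^\ell$ act on such matrices by applying the original
$2n\times2n$ matrix $J^\ell$ to each row. Since
$\la J^\ell e,e\ra=0$, we have
\[
|\Xi|=H,\qquad \sum_i|Z_i\Xi|^2=|D|^2,\qquad
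\Theta_\ell=\la\cJ^\ell\Xi,T_\ell\Xi\ra .
\]
Put
\[
\nu=\frac{\Xi}{H},\qquad Y_i=HZ_i\nu,\qquad
b_i^\ell=\la\cJ^\ell\nu,Y_i\ra .
\]
Then $Z_i\Xi=h_i\nu+Y_i$ and $Y_i\perp\nu$. By \eqref{cliff} the
vectors $\nu,\cJ^1\nu,\dots,\cJ^k\nu$ are orthonormal. Hence
\begin{equation}\label{split}
|Y|^2:=\sum_i|Y_i|^2=|D|^2-|h|^2,\qquad
|b|^2:=\sum_\ell|b^\ell|^2\leq|Y|^2 .
\end{equation}

\begin{lemma}\label{L:parts}
For each $\ell$ let $L^\ell$ be a smooth field of skew-symmetric
$m\times m$ matrices on $B_2$, such that $\|L^\ell\|_{op}\leq1$ and
$L^\ell_{ij}Z_iZ_j=T_\ell$. Let $q\geq p$, and define
\[
E_\ell\ =\ q\la h,L^\ell b^\ell\ra+L^\ell_{ij}\la\cJ^\ell Y_i,Y_j\ra
+H(Z_iL^\ell_{ij})\,b^\ell_j .
\]
If there is a constant $c>0$ such that
\begin{equation}\label{pos}
\cQ_q-2\sum_\ell|E_\ell|\ \geq\ c\,|D|^2\qquad\text{in }B_2,
\end{equation}
then \eqref{cacc} holds for this $q$.
\end{lemma}

\begin{proof}
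We fix $\ell$ and drop it from $L$, $\cJ$ and $b$. Integration by
parts gives
\begin{align*}
\int\eta^2H^{q-2}\Theta_\ell
&=\int\eta^2L_{ij}\la H^{q-1}\cJ\nu,Z_iZ_j\Xi\ra\\
&=-\int\big\la Z_i\big(\eta^2L_{ij}H^{q-1}\cJ\nu\big),h_j\nu+Y_j\big\ra .
\end{align*}
Here $Z_i(H^{q-1}\cJ\nu)=H^{q-2}\big((q-1)h_i\cJ\nu+\cJ Y_i\big)$.
Since $\cJ$ is skew-symmetric,
\[
\big\la(q-1)h_i\cJ\nu+\cJ Y_i,\ h_j\nu+Y_j\big\ra
=(q-1)h_ib_j-h_jb_i+\la\cJ Y_i,Y_j\ra .
\]
Using the skew-symmetry of $L$, and $\la\cJ\nu,h_j\nu+Y_j\ra=b_j$, we
arrive at
\[
\int\eta^2H^{q-2}\Theta_\ell=-\int\eta^2H^{q-2}E_\ell
-2\int\eta H^{q-1}\la Z\eta,Lb\ra .
\]
We insert this identity in \eqref{bochner}. By \eqref{pos},
\[
c\int\eta^2H^{q-2}|D|^2\ \leq\ C\int|\eta||Z\eta|H^{q-1}|D| ,
\]
and Young's inequality gives \eqref{cacc}.
\end{proof}

The following theorem is the central estimate of the paper.

\begin{theorem}\label{T:cacc}
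Suppose that $n>2k$, and let
\[
\Lambda\ =\ \frac{n(n-2k+2)}{k}\ ,
\]
so that $\Lambda=n^2$ for $\Hn$. Then \eqref{cacc} holds for every
$q\geq p$ such that
\begin{equation}\label{cond}
q^2\ <\ \Lambda\,\mu(q).
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{comm} we can use Lemma \ref{L:parts} with the constant
matrices $L^\ell=J^\ell/n$. For a fixed $\ell$, write
$Y_i=b_i^\ell\cJ^\ell\nu+U_i$. Then $U_i$ is orthogonal to the plane
spanned by $\nu$ and $\cJ^\ell\nu$. This plane and its orthogonal
complement are invariant under $\cJ^\ell$. Hence
$\la\cJ^\ell Y_i,Y_j\ra=\la\cJ^\ell U_i,U_j\ra$, and
\[
\big|J^\ell_{ij}\la\cJ^\ell Y_i,Y_j\ra\big|\ \leq\ \sum_i|U_i|^2\ =\
|Y|^2-|b^\ell|^2 .
\]
Summing over $\ell$ we obtain
\[
\sum_\ell|E_\ell|\ \leq\ \frac1n\Big(q\sqrt k\,|h||b|+k|Y|^2-|b|^2\Big).
\]
Together with \eqref{Qlow} and \eqref{split}, this gives
\begin{align*}
\cQ_q-2\sum_\ell|E_\ell|\ \geq\ &\Big(1-\frac{2k}{n}\Big)
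\big(|Y|^2-|b|^2\big)\\
&+\mu(q)|h|^2-\frac{2q\sqrt k}{n}|h||b|+\frac{n-2k+2}{n}|b|^2 .
\end{align*}
The quadratic form in $(|h|,|b|)$ on the second line is positive
definite exactly when \eqref{cond} holds. Since $n>2k$ and
$|D|^2=(|Y|^2-|b|^2)+|b|^2+|h|^2$, condition \eqref{pos} follows.
\end{proof}

\section{H\"older continuity on groups of Heisenberg type}\label{S:holder}

If $n>2k$, then $\Lambda>6$. We denote by
\[
q_+\ =\ \tfrac12\Big(\Lambda+\sqrt{\Lambda^2-4\Lambda}\,\Big)
\]
the larger root of $q^2=\Lambda(q-1)$. The smaller root is less than
$2$. Our first result in this section is the higher integrability of
the horizontal gradient.

\begin{theorem}\label{T:hi}
Let $\bG$ be a group of Heisenberg type. An exponent $r>p$ is
admissible in each of the following cases:

{\rm(i)} $1<p<\infty$ and $r<pQ/(Q-4)$;

{\rm(ii)} $p\geq2$, $n>2k$ and $r<\chi q_+$.
\end{theorem}

\begin{proof}
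Case (i) follows from Lemmas \ref{L:vert} and \ref{L:approx}. If
$p\geq q_+$, then (ii) is contained in (i). If $2\leq p<q_+$, then
\eqref{cond} holds for all $q\in[p,q_+)$, and (ii) follows from
Theorem \ref{T:cacc} and Lemmas \ref{L:iter} and \ref{L:approx}.
\end{proof}

Thus, for $p\geq2$ and $n>2k$, there are admissible exponents
arbitrarily close to, or larger than, $\chi q_+$. If $q_+>Q-2$, that
is, if $\chi q_+>Q$, then Lemma \ref{L:adm} gives \eqref{holder} for
all
\begin{equation}\label{alphaG}
0\ <\ \alpha\ <\ 1-\frac{Q-2}{q_+}\ .
\end{equation}

Here is our main result.

\begin{theorem}\label{T:main}
Let $n\geq1$, $N\geq1$ and $2\leq p<\infty$, and let $\Om\subset\Hn$
be open. Then every $p$-harmonic map $u:\Om\to\RR^N$ is locally
H\"older continuous. More precisely, there are $\alpha=\alpha(n,p)>0$
and $C=C(n,N,p,\alpha)$ such that \eqref{holder} holds whenever
$B_{4R}\Subset\Om$. If $n\geq3$, one can take any $0<\alpha<\alpha_n$,
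with $\alpha_n$ as in \eqref{alphan}.
\end{theorem}

\begin{proof}
Let $n\geq3$. Then $\Lambda=n^2$, $Q-2=2n$ and
$q_+=\frac n2(n+\sqrt{n^2-4})$. The upper bound in \eqref{alphaG} is
therefore $\alpha_n$, and $\alpha_n\geq\alpha_3=\sqrt5-2>0$.

If $n=1$, then $Q=4$, and every finite $r>p$ is admissible by Theorem
\ref{T:hi} (i). If $n=2$, then $Q=6$, and every $r\in(p,3p)$ is
admissible. For $p>2$ this includes exponents $r>Q$. In both cases we
conclude by Lemma \ref{L:adm}.

There remains the case $n=p=2$. Each component of $u$ then solves
$\sum X_i^2u=0$. The interior estimates of \cite{Ho} and the
Poincar\'e inequality give
$\sup_{B_1}|Xu|\leq C\|Xu\|_{L^2(B_2)}$, so that every $r>2$ is
admissible.
\end{proof}

\begin{theorem}\label{T:htype}
Let $\bG$ be a group of Heisenberg type with $n\geq5k$, and let
$p\geq2$. Then $q_+>Q-2$, and $p$-harmonic maps satisfy
\eqref{holder} for every $\alpha$ as in \eqref{alphaG}. Up to
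isomorphism, only finitely many groups of Heisenberg type have
$n<5k$.
\end{theorem}

\begin{proof}
We have $\Lambda>3n\geq Q>4$. Hence
$(Q-2)^2<Q(Q-3)<\Lambda(Q-3)$, which implies $Q-2<q_+$. For the last
statement, note that by \eqref{cliff} the space $\RR^{2n}$ is a
module over the Clifford algebra with $k$ generators. Therefore
$2n\geq2^{\lfloor k/2\rfloor}$, and only finitely many pairs $(n,k)$
satisfy $n<5k$. Each pair corresponds to finitely many modules.
\end{proof}

Letting $R\to\infty$ in \eqref{holder} we obtain a Liouville theorem.

\begin{corollary}\label{C:liou}
Let $\bG$, $p$ and $\alpha$ be as in Theorem \ref{T:main} or Theorem
\ref{T:htype}. If $u:\bG\to\RR^N$ is $p$-harmonic and
$|u(x)|=o(d(x,0)^\alpha)$ at infinity, then $u$ is constant. In
particular, for $p\geq2$ every bounded $p$-harmonic map on $\Hn$ is
constant.
\end{corollary}

\section{H\"older continuity in the singular range}\label{S:sing}

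In this section $\bG=\Hn$, so that $m=2n+1$ and $\chi=(n+1)/n$. We
first record what Theorem \ref{T:cacc} gives for $p<2$.

\begin{theorem}\label{T:pn}
Let $n\geq3$ and $p_n<p<2$, with $p_n$ as in \eqref{pn}. Then some
$r>Q$ is admissible.
\end{theorem}

\begin{proof}
The assumption on $p$ gives $(p-1)(2n+1-p)>4$, which is \eqref{cond}
for $q=2n$. It also implies $p-1>2/n$. Hence $n^2(p-1)>2n>p^2$, which
is \eqref{cond} for $q=p$. Since $\mu$ is affine, \eqref{cond} holds
on an interval $[p,q_1]$ with $q_1>2n$. By Theorem \ref{T:cacc} and
Lemmas \ref{L:iter} and \ref{L:approx}, the exponent $\chi q_1>Q$ is
admissible.
\end{proof}

The restriction $p>p_n$ arises because $\mu(q)\to0$ as $p\to1$.
However, $\cQ_q$ degenerates only when $P$ is close to a rank one
projection and $h$ is close to its range. Indeed, if we set
\[
\omega^2\ =\ |h|^2-\la Ph,h\ra\ \geq\ 0,
\]
then for $1<p<2$ definition \eqref{Q} gives
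\begin{equation}\label{Qsing}
\cQ_q\ \geq\ |Y|^2+(p-1)|h|^2+(q-p)\,\omega^2 .
\end{equation}
We will choose the matrix $L$ in Lemma \ref{L:parts} in such a way
that $Lh$ is controlled by $\omega$ alone.

\begin{theorem}\label{T:sing}
Let $n\geq40$ and $1<p<2$. Then $r=n(n+1)/12$ is admissible.
\end{theorem}

\begin{proof}
Write $\nu_j=\xi_j/H\in\RR^N$ and $Y_{ij}=HZ_i\nu_j$. Then
\[
P_{ij}=\nu_i\cdot\nu_j,\qquad\sum_j|\nu_j|^2\leq1,\qquad
\sum_{i,j}|Y_{ij}|^2\leq|Y|^2 .
\]
For $x\in\RR^m$ the vector $Jx$ is orthogonal to $x$, and
$|Jx|\leq|x|$. Since $P\geq0$ and $\operatorname{tr}P\leq1$, it
follows that
\begin{equation}\label{trace}
\la Px,x\ra+\la PJx,Jx\ra\ \leq\ |x|^2 .
\end{equation}
We define
\[
K=J-PJ-JP,\qquad g=\sum_{j=1}^{2n}|\nu_j|^2\in[0,1],\qquad
L=\frac{K}{n-g}\ .
\]
The matrix $K$ is skew-symmetric. Since
$2K=(I-2P)J+J(I-2P)$, we have $\|K\|_{op}\leq1$. Moreover, $JJ^t=J^tJ$
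is the projection onto the first $2n$ coordinates, so that
$K_{ij}J_{ij}=2n-2g$. By \eqref{comm},
\[
L_{ij}Z_iZ_j\ =\ \tfrac12L_{ij}J_{ij}\,T\ =\ T .
\]
Thus $L$ satisfies the hypotheses of Lemma \ref{L:parts}, and
$\|L\|_{op}\leq1/(n-1)$. We estimate the three terms of $E=E_1$ in
turn, using $|b|\leq|Y|$.

For the first term, write $Kh=J(I-P)h-PJh$. Since $0\leq P\leq I$, we
have $|(I-P)h|^2\leq\omega^2$. By \eqref{trace} we also have
$|PJh|^2\leq\la PJh,Jh\ra\leq\omega^2$. Hence $|Kh|\leq2\omega$, and
\begin{equation}\label{e1}
q\,|\la h,Lb\ra|\ =\ q\,|\la Lh,b\ra|\ \leq\ \frac{2q}{n-1}\,\omega|Y| .
\end{equation}
For the second term we simply have
\begin{equation}\label{e2}
|L_{ij}\la\cJ Y_i,Y_j\ra|\ \leq\ \frac{|Y|^2}{n-1}\ .
\end{equation}

For the third term, we use $HZ_iP_{lj}=Y_{il}\cdot\nu_j+\nu_l\cdot
Y_{ij}$ to compute
\begin{align*}
-H(Z_iK_{ij})b_j\ =\ &\ Y_{ii}\cdot\big(\nu_l(Jb)_l\big)
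+(J_{il}Y_{il})\cdot(\nu_jb_j)\\
&+\nu_i\cdot Y_{il}\,(Jb)_l+J_{il}\nu_l\cdot Y_{ij}\,b_j .
\end{align*}
Each of the last two terms is at most $|Y||b|$ in absolute value. The
matrices $I$ and $J$ are orthogonal for the Hilbert-Schmidt product,
with norms $\sqrt{2n+1}$ and $\sqrt{2n}$. Therefore
\[
|Y_{ii}|^2+|J_{il}Y_{il}|^2\ \leq\ (2n+1)|Y|^2 ,
\]
where the sums are taken inside the norms. By \eqref{trace},
\[
|\nu_l(Jb)_l|^2+|\nu_jb_j|^2\ =\ \la PJb,Jb\ra+\la Pb,b\ra\ \leq\ |b|^2 .
\]
So the first two terms add up to at most $\sqrt{2n+1}\,|Y||b|$.
Finally, $H|Zg|\leq2|Y|$. Altogether,
\begin{equation}\label{e3}
|H(Z_iL_{ij})b_j|\ \leq\
\left(\frac{\sqrt{2n+1}+2}{n-1}+\frac{2}{(n-1)^2}\right)|Y|^2 .
\end{equation}

The quantity
\[
\frac{2}{n-1}\Big(3+\sqrt{2n+1}+\frac{2}{n-1}\Big)
\]
decreases in $n$, and is less than $5/8$ at $n=40$. From
\eqref{Qsing} and \eqref{e1}--\eqref{e3} we deduce
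\[
\cQ_q-2|E|\ \geq\ \frac38|Y|^2-\frac{4q}{n-1}\,\omega|Y|
+(q-p)\,\omega^2+(p-1)|h|^2 .
\]
Hence \eqref{pos}, and with it \eqref{cacc}, holds provided that
\begin{equation}\label{cond2}
32\,q^2\ <\ 3(n-1)^2(q-p).
\end{equation}
Recall that $p<2$. For $q=\chi p$, condition \eqref{cond2} follows
from $64(n+1)^2<3n(n-1)^2$. For $q=n^2/12$ it follows from
\[
\frac89\ <\ \Big(1-\frac1n\Big)^2\Big(1-\frac{24}{n^2}\Big).
\]
Both inequalities hold for $n\geq40$. By convexity, \eqref{cond2}
holds for all $q\in[\chi p,n^2/12]$. Lemmas \ref{L:vert} and
\ref{L:iter} now give
\[
p\ \rightsquigarrow\ \chi p\ \rightsquigarrow\ \chi n^2/12\ =\
n(n+1)/12 ,
\]
and Lemma \ref{L:approx} completes the proof.
\end{proof}

For $r=n(n+1)/12$ one has $1-Q/r=1-24/n$, which is smaller than
$\alpha_n$. Combining Lemma \ref{L:adm} with Theorems \ref{T:hi},
\ref{T:main}, \ref{T:pn} and \ref{T:sing}, we arrive at the following
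picture.

\begin{theorem}\label{T:summa}
For every $N\geq1$, the $\RR^N$-valued $p$-harmonic maps on open
subsets of $\Hn$ satisfy \eqref{holder} in each of the following
cases:

{\rm(i)} $n=1$ and $1<p<\infty$, with any $\alpha<1$;

{\rm(ii)} $n=2$ and $p\geq2$, with any $\alpha<1-2/p$ if $p>2$, and
any $\alpha<1$ if $p=2$;

{\rm(iii)} $n\geq3$ and $p\geq2$, with any $\alpha<\alpha_n$;

{\rm(iv)} $n\geq3$ and $p_n<p<2$, with some $\alpha=\alpha(n,p)>0$;

{\rm(v)} $n\geq40$ and $1<p<\infty$, with $\alpha=1-24/n$.

\noindent In each case $\alpha\leq1-Q/r$ for an admissible exponent
$r$.
\end{theorem}

\section{H\"older continuity on CR manifolds}\label{S:cr}

In this last section we allow variable coefficients and a right-hand
side. Let $\Om\subset\Hn$ be open, and let $\varrho>0$ be continuous
on $\Om$. Let $S$ be a continuous field of $2n\times2n$ matrices with
$S^tJS=J$, and put $\widetilde X_j=\sum_{i=1}^{2n}S_{ij}X_i$, so that
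$\widetilde Xu=(Xu)S$.

\begin{theorem}\label{T:var}
Let $r$ be admissible for $(\Hn,p)$, and let $\max\{p,Q\}<s<r$.
Suppose that $F\in L^{s/(p-1)}_{\rm loc}(\Om)$, and that
$u\in S^{1,p}_{\rm loc}(\Om;\RR^N)$ satisfies
\[
\int_\Om\varrho\,|\widetilde Xu|^{p-2}\la\widetilde Xu,\widetilde
X\varphi\ra=\int_\Om\la F,X\varphi\ra,\qquad
\varphi\in C_0^\infty(\Om;\RR^N).
\]
Then $u$ is locally H\"older continuous with exponent $1-Q/s$ with
respect to $d$.
\end{theorem}

\begin{proof}
We freeze the coefficients. Let $x_0$ range over a compact subset of
$\Om$, on which the constants may depend. Let $B_R=B(x_0,R)$ with $R$
small, and set
\[
S_0=S(x_0),\qquad\|f\|^p=\varrho(x_0)\int_{B_R}|fS_0|^p .
\]
Let $v$ minimize $\|Xv\|$ in $u+S^{1,p}_0(B_R)$. The map
$\Phi(z,t)=(S_0z,t)$ is a measure preserving automorphism of $\Hn$.
It is bi-Lipschitz for $d$, and $X(v\circ\Phi)=((Xv)S_0)\circ\Phi$.
Thus $v\circ\Phi$ is $p$-harmonic. By \eqref{rh} and H\"older's
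inequality,
\begin{equation}\label{decay}
\int_{B_\rho}|Xv|^p\ \leq\ C\Big(\frac\rho R\Big)^{Q-\frac{pQ}{r}}
\int_{B_R}|Xv|^p,\qquad0<\rho\leq R .
\end{equation}

The map $u$ minimizes
$\frac1p\int_{B_R}\varrho|\widetilde Xu|^p-\int_{B_R}\la F,Xu\ra$ in
the same class, and $\|Xv\|\leq\|Xu\|$. Comparing $u$ with $v$, and
using the continuity of $\varrho$ and $S$, we find
\begin{equation}\label{gap}
\|Xu\|^p-\|Xv\|^p\ \leq\ \theta(R)\|Xu\|^p+C\|F\|_{L^{p'}(B_R)}\|Xu\| ,
\end{equation}
where $\theta(R)\to0$ as $R\to0$, uniformly in $x_0$. The minimality
of $v$ also gives $\|Xv\|\leq\|\frac12(Xu+Xv)\|$. By the uniform
convexity of $L^p$, for every $\sigma\in(0,1)$ there is $C_\sigma$
such that
\begin{equation}\label{uc}
\|Xu-Xv\|^p\ \leq\ \sigma\|Xu\|^p+C_\sigma\big(\|Xu\|^p-\|Xv\|^p\big).
\end{equation}
Indeed, if $\|Xu-Xv\|^p>\sigma\|Xu\|^p$, then
$\|Xv\|\leq(1-\delta)\|Xu\|$ with $\delta=\delta(\sigma,p)>0$, and
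one can take $C_\sigma=2^p/\delta$.

Let $\phi(\rho)=\int_{B_\rho}|Xu|^p$. From
\eqref{decay}--\eqref{uc} and Young's inequality we obtain, for
$0<\rho\leq R\leq R(\sigma)$,
\[
\phi(\rho)\ \leq\ C\Big[\Big(\frac\rho R\Big)^{Q-\frac{pQ}{r}}
+\sigma\Big]\phi(R)+C(\sigma,F)\,R^{Q-\frac{pQ}{s}},
\]
with $C$ independent of $\sigma$. Since $Q-pQ/r>Q-pQ/s>0$, for small
$\sigma$ the iteration lemma \cite[Chapter III, Lemma 2.1]{Gi} gives
$\phi(\rho)\leq C\rho^{Q-pQ/s}$ for all small $\rho$, uniformly in
$x_0$. We conclude by Lemma \ref{L:morrey}.
\end{proof}

\begin{corollary}\label{C:cr}
Let $M$ be a strictly pseudoconvex CR manifold of dimension $2n+1$,
endowed with the Levi metric of a contact form and with a smooth
positive measure $\lambda$. Let $p\geq2$ or, more generally, let
$(n,p)$ be as in Theorem \ref{T:summa}. Then every $\RR^N$-valued
local minimizer of the horizontal energy $\int|\nabla_Hu|^p\,d\lambda$
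is locally H\"older continuous, with any exponent smaller than one
provided by Theorem \ref{T:summa}.
\end{corollary}

\begin{proof}
By Darboux's theorem we may identify the contact form locally with
that of $\Hn$. An orthonormal frame for the Levi metric which is
adapted to the CR structure is, up to a constant factor, a symplectic
frame of the contact distribution. The energy therefore takes the
form $\int\varrho|\widetilde Xu|^p$, with $\varrho$ and $S$ as above.
The conclusion follows from Theorem \ref{T:var} with $F=0$, on
letting $s$ approach $r$.
\end{proof}

\end{document}
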